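\documentclass{amsproc}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\allowdisplaybreaks
\def\sumx{\sideset{}{^\star}\sum}
\def\sumd{\sideset{}{^{\delta}}\sum}
\def\nd{\mathrm{d}}
\def\CA{\mathcal{A}}
\def\CL{\mathcal{L}}
\def\CN{\mathcal{N}}
\def\CS{\mathcal{S}}
\def\CK{\mathcal{K}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\ve{\varepsilon}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Sixth and Eighth Moments of Maass $L$-functions]{The Sixth and Eighth Moments of Maass $L$-functions near the Special Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We confirm unconditionally the Keating--Snaith predictions for the sixth and eighth moments of Hecke--Maass $L$-functions in shrinking windows around the special points $1/2+it_f$. For instance,
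$$\sum_{t_f\leqslant T}\frac{\omega_f}{2\eta}\int_{-\eta}^{\eta}|L(1/2+it_f+iy,f)|^8\nd y\sim 24024\,a_4\frac{T^2}{\pi^2}\frac{(\log T)^{16}}{16!}$$
whenever $\eta\leqslant1$ and $\eta\log T\to\infty$. At the special points themselves, the constant in the sixth moment, conjecturally $42$, is shown to lie between $40$ and $44$. The method also gives asymptotic formulae for the second moments of $\mathrm{GL}_3\times\mathrm{GL}_2$ and $\mathrm{GL}_4\times\mathrm{GL}_2$ $L$-functions in the same windows. All of this follows from a spectral mean value formula for Dirichlet polynomials of length up to $T^2$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Fix an orthonormal basis of Hecke--Maass cusp forms $f$ for $\mathrm{SL}_2(\mathbf Z)$, each of them even or odd. We write $\sum^\delta$ for a sum over the even ($\delta=0$) or the odd ($\delta=1$) forms. Denote by $1/4+t_f^2$ ($t_f>0$) and $\lambda_f(n)$ the Laplace and Hecke eigenvalues, and by $\rho_f(1)$ the coefficient of $\sqrt yK_{it_f}(2\pi y)e(x)$ in $f(x+iy)$. The harmonic weights satisfy
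\[
\omega_f=\frac{|\rho_f(1)|^2}{\cosh\pi t_f},\qquad \sumd_{t_f\leqslant T}\omega_f\sim\frac{T^2}{2\pi^2}.
\]
At the special point $s_f=1/2+it_f$, which comes from the deformation theory of Phillips and Sarnak \cite{PS}, the conductor of $L(s,f)$ drops from $t_f^2$ to $t_f$.

Qi \cite{Qi1} evaluated the first and second moments of $L(s_f,f)$. In \cite{Qi2} he found a secondary term in the first moment, and proposed the higher moments as a testing ground for the moment conjectures. For these, Luo \cite{Luo}, Young \cite{You}, and Chandee and Li \cite{CL3} proved
\begin{equation}\label{eq:known}
\sum_{t_f\leqslant T}\omega_f|L(s_f,f)|^{2k}\ll_\ve T^{2+\ve},\qquad k=2,3,4,
\end{equation}
respectively. The eighth moment sits exactly at the convexity threshold.

Our aim is to evaluate the sixth and eighth moments asymptotically. Near $s_f$ the mean spacing of zeros is $2\pi/\log t_f$, and our window only has to contain an unbounded number of these spacings.

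\begin{theorem}\label{thm:main}
Let $0<\eta=\eta(T)\leqslant1$ with $\eta\log T\to\infty$. Then
\begin{align}
\sumd_{t_f\leqslant T}\frac{\omega_f}{2\eta}\int_{-\eta}^\eta|L(s_f+iy,f)|^6\nd y&\sim\frac{42}{\zeta(3)}\,\frac{T^2}{2\pi^2}\frac{(\log T)^9}{9!},\\
\sumd_{t_f\leqslant T}\frac{\omega_f}{2\eta}\int_{-\eta}^\eta|L(s_f+iy,f)|^8\nd y&\sim24024\,a_4\frac{T^2}{2\pi^2}\frac{(\log T)^{16}}{16!},
\end{align}
where
\[
a_4=\prod_p\Big(1-\frac1p\Big)^4\Big(1+\frac4p+\frac{10}{p^2}+\frac4{p^3}+\frac1{p^4}\Big).
\]
\end{theorem}

With no vertical average at all, we determine the sixth moment to within $5\%$.

\begin{theorem}\label{thm:point}
For some $\vartheta=\vartheta(T)$ with $|\vartheta|\leqslant2+o(1)$, we have
\begin{align}
\sumd_{t_f\leqslant T}\omega_f|L(s_f,f)|^6&=\frac{42+\vartheta}{\zeta(3)}\,\frac{T^2}{2\pi^2}\frac{(\log T)^9}{9!},\\
\sumd_{t_f\leqslant T}\omega_f|L(s_f,f)|^8&\leqslant(48048+o(1))\,a_4\frac{T^2}{2\pi^2}\frac{(\log T)^{16}}{16!}.
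\end{align}
\end{theorem}

\subsection{Previous Examples: the Constants 42 and 24024}

For the Riemann zeta function these constants were predicted by Conrey--Ghosh and Conrey--Gonek (see \cite{CG}). Keating and Snaith \cite{KS} explained them by random matrices, and they are expected in every unitary family \cite{CFKRS}.

For Dirichlet $L$-functions, averaged over the modulus and over a vertical segment of fixed length, Conrey, Iwaniec, and Soundararajan \cite{CIS} evaluated the sixth moment. The eighth moment was evaluated by Chandee and Li \cite{CL1} under the Generalized Riemann Hypothesis, and by Chandee, Li, Matom\"aki, and Radziwi\l\l\ \cite{CLMR} unconditionally. The closest relative of our family is that of cusp forms for $\Gamma_1(q)$, whose vertically averaged sixth moment is evaluated in \cite{CL2}. We know of no earlier asymptotic formula for either moment near the special points.

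\subsection{Rankin--Selberg $L$-functions}

We treat the following representations together.

\begin{defn}\label{defn:Pi}
Let $k=3$ or $4$. Let $\Pi$ be an automorphic representation of $\mathrm{GL}_k$ over $\mathbf Q$ of one of two types:
\begin{enumerate}
\item[(I)] $\Pi=1\boxplus\cdots\boxplus1$, so that $L(s,\Pi\times f)=L(s,f)^k$;
\item[(II)] $\Pi$ is cuspidal, or $\Pi=\pi_1\boxplus\pi_2$ with $\pi_1,\pi_2$ cuspidal on $\mathrm{GL}_2$. The cuspidal representations have level one and trivial central character.
\end{enumerate}
Let $\kappa$ be the order of the pole of $L(s,\Pi\times\widetilde\Pi)$ at $s=1$. Thus $\kappa=k^2$ in type (I), while in type (II) $\kappa=1,2,4$ according as $\Pi$ is cuspidal, $\pi_1\neq\pi_2$, or $\pi_1=\pi_2$.
\end{defn}

Let $\alpha_p$ be the Satake parameter of $\Pi$ and $s_\lambda$ the Schur polynomial. By Cauchy's identity,
\[
L(s,\Pi\times f)=\sum_{d,n\geqslant1}\frac{A(d,n)\lambda_f(n)}{(d^2n)^s},\qquad A(p^a,p^b)=s_{(a+b,a)}(\alpha_p),
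\]
where $A(d,n)$ is multiplicative and $A(1,n)=\lambda_\Pi(n)$. Put
\[
a_\Pi=\lim_{z\to0^+}z^\kappa\sum_{d,n}\frac{|A(d,n)|^2}{(d^2n)^{1+z}}.
\]
We check in \S\ref{sec:coeff} that $0<a_\Pi<\infty$, and that in type (I) it is $1/\zeta(3)$ or $a_4$. Let $g_\Pi=42$ or $24024$ in type (I), for $k=3$ or $4$, and let $g_\Pi=2(k/2)^\kappa$ in type (II). The next theorem contains Theorems \ref{thm:main} and \ref{thm:point}.

\begin{theorem}\label{thm:RS}
Define $\mathcal M(T,y)$ by
\[
\sumd_{t_f\leqslant T}\omega_f|L(s_f+iy,\Pi\times f)|^2=\mathcal M(T,y)\,a_\Pi\frac{T^2}{2\pi^2}\frac{(\log T)^\kappa}{\kappa!}.
\]
For $\eta$ as in Theorem \ref{thm:main},
\begin{equation}\label{eq:RS1}
\frac1{2\eta}\int_{-\eta}^\eta\mathcal M(T,y)\nd y=g_\Pi+o(1).
\end{equation}
Uniformly for $|y|\leqslant1$,
\begin{equation}\label{eq:RS2}
\mathcal M(T,y)\leqslant2g_\Pi+o(1),\qquad\text{and}\qquad|\mathcal M(T,y)-g_\Pi|\leqslant2+o(1)\ \text{ if }k=3.
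\end{equation}
\end{theorem}

The Ramanujan conjecture is not assumed. For cusp forms on $\mathrm{GL}_3$ and $\mathrm{GL}_4$, the bound $O(T^{2+\ve})$ is due to Young \cite{You} and to Chandee and Li \cite{CL3}, with recent new proofs by Qi and Qiao \cite{QQ1} and by L.~Li \cite{Li}. Taking $\pi_1=\pi_2$ holomorphic gives the fourth moment of $L$-functions of Phillips--Sarnak type.

\subsection{Remarks}

We obtain leading terms only, and we do not prove an asymptotic formula at $y=0$. What is missing there is a single cross term, which contains the Weyl sum of $\exp(2ikt_f\log(t_f/\pi e))$ over the spectrum. Already for $k=3$, a formal stationary phase calculation turns this into a sum of $S(1,\pm1;c)e(-2\sqrt c)/\sqrt c$ over $c\asymp T^2$, where the Weil bound saves nothing.

The main difficulty is that in type (I) both the Eisenstein and the Kloosterman terms of the Kuznetsov formula exceed the moment by a power of $T$. For upper bounds, their cancellation was exploited in \cite{Luo,You,QQ2}. We compute neither term. Instead we subtract from $A(d,n)$ its major-arc model, built out of Ramanujan sums. The Vorono\"i formula shows that cusp forms hardly see the model, and for the remainder only the diagonal survives. Thus $42$ and $24024$ appear as $L^2$-masses on minor arcs.

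Several ingredients come from elsewhere. Major-arc models and minor-arc masses are familiar from variances in arithmetic progressions \cite{BF,HS}. Trimming the approximate functional equation by means of a bound that is sharp in the logarithms is the strategy of \cite{CLMR}. The splitting in Lemma \ref{lem:arcs} extends an identity of Luo (see \cite[Lemma 2.1]{QQ2}). Plancherel's theorem is used in \cite{Li}, as in Lemma \ref{lem:major}, to pass to Dirichlet twists, though with a loss of $T^\ve$ that we cannot afford.

\subsection{The Mean Value Formula}

Write $\CL=\log T$. Fix a non-zero $w\geqslant0$ in $C_c^\infty(0,\infty)$. Fix also a smooth non-increasing $V$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $W_0(x)=V(x)-V(2x)$.

\begin{defn}
For functions $F,F'$ on the basis, set
\[
\langle F,F'\rangle=\frac1{\mathcal W}\sumd_f\omega_fw(t_f/T)F(f)\overline{F'(f)},\qquad\mathcal W=\frac1{\pi^2}\int_0^\infty w(t/T)\,t\,\nd t,
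\]
and $\|F\|^2=\langle F,F\rangle$. For a weight $U$, define the functions of $f$
\[
\CA[U]=\sum_{d,n}\frac{A(d,n)\lambda_f(n)}{(d^2n)^{s_f}}U(d^2n),\qquad\CA_y(\theta)=\CA\big[x^{-iy}V(x/T^\theta)\big].
\]
\end{defn}

\begin{defn}\label{defn:G}
In type (II) put $G(\theta)=\theta^\kappa$. In type (I), with $x=\max\{\theta-1,0\}$, put
\begin{align*}
G(\theta)&=\theta^9-756x^5+504x^6-216x^7-3x^9,\\
G(\theta)&=\theta^{16}-160160x^{10}+174720x^{11}-80080x^{12}+13440x^{13}-1440x^{14}-4x^{16},
\end{align*}
for $k=3$ and $k=4$ respectively.
\end{defn}

These two polynomials are the ones conjectured by Conrey and Gonek \cite{CG} for the zeta function. In all cases,
\begin{equation}\label{eq:Gvalues}
G(1)=1,\qquad2G(k/2)=g_\Pi,\qquad\text{and}\qquad G(2)=g_\Pi-1\ \text{ if }k=3.
\end{equation}

\begin{theorem}\label{thm:mean}
There are constants $C,J$ with the following properties.

{\rm(i)} For smooth $W$ supported in $[1/2,2]$ and all $X>0$,
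\[
\big\|\CA[W(\cdot/X)]\big\|\ll_\ve\|W\|_{C^J}(1+X/T^2)^C\CL^{(\kappa-1)/2+\ve}.
\]

{\rm(ii)} For fixed $0<\theta\leqslant\theta'\leqslant2$, uniformly for $y\in\mathbf R$,
\[
\langle\CA_y(\theta),\CA_y(\theta')\rangle=G(\theta)\,a_\Pi\frac{\CL^\kappa}{\kappa!}+o\big((1+|y|)^C\CL^\kappa\big).
\]
\end{theorem}

\subsection*{Convention}
Implied constants may depend on $\Pi,w,V,\ve$. The letter $C$ denotes a constant depending only on $\Pi$, not always the same one. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. We write $\tau$, $\varphi$, $c_q(n)$ for the divisor function, Euler's function, and the Ramanujan sum, and $\widetilde\phi$ for the Mellin transform. A star restricts a sum to reduced residues or to primitive characters.

\section{Proof of Theorem \ref{thm:RS}: the Asymptotic Formulae}

In this section we assume Theorem \ref{thm:mean}. Put $\CK=a_\Pi\CL^\kappa/\kappa!$ and $L_y=L(s_f+iy,\Pi\times f)$.

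\subsection{Preparation: the Approximate Functional Equation}

For $t_f\asymp T$ large, $L(s,\Pi\times f)$ is entire and equals $\gamma_f(s)L(1-s,\widetilde\Pi\times f)$. By \cite{LRS} there is $\sigma_0>0$ such that $\gamma_f$ is holomorphic for $\mathrm{Re}(s)\leqslant1/2+\sigma_0$. The numbers $\gamma_y=\gamma_f(s_f+iy)$ have modulus one. Stirling's formula gives
\begin{equation}\label{eq:gamma}
\gamma_f(s_f+u)\ll_\sigma T^{-k\sigma}(1+|u|)^{2k|\sigma|},\qquad
\gamma_y=\gamma_{y_0}T^{-ik(y-y_0)}\big(1+O(|y-y_0|)\big),
\end{equation}
for $\mathrm{Re}(u)=\sigma\leqslant\sigma_0$ and $|y|,|y_0|\leqslant1$.

\begin{lem}\label{lem:afe}
If $\theta+\theta'=k$ with $\theta,\theta'\leqslant2$, and $|y|\leqslant1$, then
\[
\big\|L_y-\CA_y(\theta)-\gamma_y\overline{\CA_y(\theta')}\big\|^2\ll\CL^{\kappa-1+\ve}.
\]
\end{lem}

\begin{proof}
Let $z=s_f+iy$ and let $B$ be large. Mellin inversion and the functional equation give
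\[
\CA_y(\theta)=L_y+\frac1{2\pi i}\int_{(-B)}\gamma_f(z+u)\sum_{d,n}\frac{\overline{A(d,n)}\lambda_f(n)}{(d^2n)^{\bar z-u}}\,\widetilde V(u)T^{\theta u}\nd u.
\]
Insert $1=\sum_{j\in\mathbf Z}W_0(d^2n/2^jT^{\theta'})$. For $j\leqslant0$ move the contour to $\mathrm{Re}(u)=\sigma_0$. The pole at $u=0$ contributes $-\gamma_y\overline{\CA_y(\theta')}$ in total. By \eqref{eq:gamma}, the $j$-th remaining integral is
\[
\ll_A2^{j\sigma}\int_{(\sigma)}\big|\CA[W_u(\cdot/2^jT^{\theta'})]\big|\,\frac{|\nd u|}{(1+|u|)^A},\qquad W_u(x)=x^{\bar u-iy}W_0(x),
\]
where $\sigma=\sigma_0$ for $j\leqslant0$ and $\sigma=-B$ for $j>0$. Now apply Theorem \ref{thm:mean}(i) and sum over $j$.
\end{proof}

\subsection{The Moments at a Point}

Taking $\theta=\theta'=k/2$ and using Theorem \ref{thm:mean}(ii) and \eqref{eq:Gvalues}, we get
\begin{equation}\label{eq:cross}
\|L_y\|^2=(g_\Pi+o(1))\CK+2\,\mathrm{Re}\big\langle\CA_y(k/2),\gamma_y\overline{\CA_y(k/2)}\big\rangle\leqslant(2g_\Pi+o(1))\CK.
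\end{equation}

Now let $k=3$, and put
\[
\mathcal C=\CA_y(2)-\CA_y(1),\qquad\mathcal D=\CA_y(1)+\gamma_y\overline{\CA_y(1)}.
\]
Apply Lemma \ref{lem:afe} with $(\theta,\theta')=(2,1)$ and $(1,2)$. Up to errors of norm $o(\sqrt\CK)$, it gives $L_y=\mathcal C+\mathcal D$ and $\mathcal C=\gamma_y\overline{\mathcal C}$. Theorem \ref{thm:mean}(ii) gives $\langle\mathcal C,\CA_y(1)\rangle=o(\CK)$. Hence also
\[
\langle\mathcal C,\gamma_y\overline{\CA_y(1)}\rangle=\langle\gamma_y\overline{\mathcal C},\gamma_y\overline{\CA_y(1)}\rangle+o(\CK)=o(\CK).
\]
Thus $\|L_y\|^2=\|\mathcal C\|^2+\|\mathcal D\|^2+o(\CK)$. By \eqref{eq:Gvalues} we have $\|\mathcal C\|^2\sim(g_\Pi-2)\CK$ and $\|\mathcal D\|^2\leqslant(4+o(1))\CK$. Therefore
\begin{equation}\label{eq:pm2}
\big|\,\|L_y\|^2-g_\Pi\CK\big|\leqslant(2+o(1))\CK.
\end{equation}

\subsection{The Short Vertical Average}

We claim that
\begin{equation}\label{eq:smooth}
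\frac1{2\eta}\int_{-\eta}^\eta\|L_y\|^2\nd y\sim g_\Pi\CK.
\end{equation}
For fixed $\theta<k/2$ we have $\|\CA_y(k/2)-\CA_y(\theta)\|^2=(G(k/2)-G(\theta)+o(1))\CK$. In view of \eqref{eq:cross} and the continuity of $G$, it suffices to show that $\langle\CA_y(\theta)^2,\gamma_y\rangle$ has mean value $o(\CK)$ on $[-\eta,\eta]$.

Cut this interval into equal pieces $[y_0,y_0+\eta_0]$, with $\eta_0\to0$ and $\eta_0\CL\to\infty$. By \eqref{eq:gamma}, on such a piece the integrand is $F(y)+o(\CK)$, where
\[
F(y)=T^{ik(y-y_0)}\langle\CA_y(\theta)^2,\gamma_{y_0}\rangle.
\]
For all real $y$ we have $F(y)\ll(1+|y|)^C\CK$. Moreover $F$ is a finite combination of exponentials $e^{i\xi y}$ with $\xi\geqslant(k-2\theta)\CL-\log4$. So if $\psi$ is a Schwartz function with compactly supported Fourier transform, then $\int\psi(v)F(y_0+\eta_0v)\nd v=0$ for large $T$. Such $\psi$ approximate the indicator of $[0,1]$ in $L^1((1+|v|)^C\nd v)$. This proves \eqref{eq:smooth}.

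\subsection{Removal of the Smooth Weight}

By \eqref{eq:cross} and dyadic summation, the forms with $t_f\leqslant\ve T$ contribute $O(\ve^2T^2\CL^\kappa)$, with a constant independent of $\ve$ and of $|y|\leqslant1$. Approximate the indicator of $[\ve,1]$ from above and below by weights $w$. By positivity, \eqref{eq:cross}--\eqref{eq:smooth} then give \eqref{eq:RS1} and \eqref{eq:RS2}. \qed

\section{Preliminaries}

From now on $W$ denotes a smooth function supported in $[1/2,2]$ with $\|W\|_{C^J}\ll1$, where $J$ is a sufficiently large constant.

\subsection{The Coefficients}\label{sec:coeff}

\begin{lem}\label{lem:coeff}
There is a multiplicative function $\fb\geqslant1$, with $\fb(l)\leqslant\fb(d)$ for $l\mid d$, such that for each fixed $j$
\begin{equation}\label{eq:b}
\sum_{d\leqslant D}\frac{\tau(d)^j\fb(d)^2}{d}\ll(\log2D)^{O_j(1)},
\end{equation}
and there are numbers $B_{d,l}(j)$ with
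\begin{equation}\label{eq:conv}
A(d,ln)=\sum_{j\mid n}B_{d,l}(j)\lambda_\Pi(n/j),\qquad\sum_j\frac{|B_{d,l}(j)|}{\sqrt j}\leqslant\fb(d)\fb(l).
\end{equation}
In type {\rm(I)} one may take $\fb=\tau^C$ for any large $C$.
\end{lem}

\begin{proof}
Let $\mu_1\geqslant\dots\geqslant\mu_k$ be the moduli of the entries $\alpha_i$ of $\alpha_p$, and put $\fm_p=\mu_1\mu_2$. By unitarity, $\mu_2\geqslant1\geqslant\mu_3$. For a partition $\lambda$,
\begin{equation}\label{eq:schur}
|s_\lambda(\alpha_p)|\leqslant(\lambda_1+1)^6\mu_1^{\lambda_1}\cdots\mu_k^{\lambda_k}.
\end{equation}
For $m\geqslant a$, sum a geometric series in the bialternant formula for $s_\lambda$ to get
\[
\prod_i(1-\alpha_ix)\sum_{b\geqslant0}s_{(m+b,a)}(\alpha_p)x^b=\sum_{\epsilon_2,\dots,\epsilon_k\in\{0,1\}}(-x)^{\epsilon_2+\dots+\epsilon_k}s_{(m,a+\epsilon_2,\epsilon_3,\dots,\epsilon_k)}(\alpha_p).
\]
Here terms whose index is not a partition vanish. Take $a=v_p(d)$ and $m=v_p(dl)$. Since $\mu_i\leqslant\sqrt p$, we obtain \eqref{eq:conv} with $\fb(p^a)=(a+1)^C\fm_p^a$.

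The number $\fm_p$ is the largest modulus of a Satake parameter of $\wedge^2\Pi$. This representation is an isobaric sum of unitary cuspidal ones: it is $\widetilde\Pi$ for $k=3$, and for $k=4$ see \cite{Kim,Ram}. Hence $\fm_p\leqslant p^{1/2-1/37}$ by \cite{LRS}. Since $\mu_3\leqslant1$, we have $|\alpha_1+\alpha_2|\leqslant|\lambda_\Pi(p)|+2$, and then $\fm_p\ll1+|\lambda_\Pi(p)|+|\lambda_{\wedge^2\Pi}(p)|$. Rankin--Selberg theory gives $\sum_{p\leqslant D}\fm_p^2/p\ll\log\log3D$. The sum in \eqref{eq:b} is at most $\prod_{p\leqslant D}(1+O_j(\fm_p^2/p))$, so \eqref{eq:b} follows.
\end{proof}

Rankin--Selberg theory also gives $\sum_{n\leqslant N}|\lambda_\Pi(n)|^2\ll N(\log2N)^{\kappa-1}$. By \eqref{eq:conv},
\begin{equation}\label{eq:l2}
\sum_{N/2\leqslant n\leqslant2N}\frac{|A(d,n)|^2}n\ll\fb(d)^2(\log3N)^{\kappa-1},\qquad N\geqslant1/2.
\end{equation}
The Euler factor of $L(s,\Pi\times\widetilde\Pi)$ is $\sum_\lambda|s_\lambda(\alpha_p)|^2p^{-|\lambda|s}$. For real $s\geqslant1$, the terms with $\lambda_2\geqslant1$ contribute $O(\fm_p^2/p^2)$ by \eqref{eq:schur}, and this is summable over $p$. Hence $a_\Pi$ exists and is positive. Likewise the limits below exist, and dominated convergence with \eqref{eq:l2} gives the second identity:
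\begin{equation}\label{eq:ad}
a_\Pi(d)=\lim_{z\to0^+}z^\kappa\sum_n\frac{|A(d,n)|^2}{n^{1+z}},\qquad a_\Pi=\sum_d\frac{a_\Pi(d)}{d^2}.
\end{equation}
In type (I) the Euler factor of $a_\Pi$ is $(1-x)^{k^2}\sum_{\lambda_3=0}s_\lambda(1^k)^2x^{|\lambda|}$ at $x=1/p$. The sum is the Hilbert series of the $k\times k$ matrices of rank at most two. It equals
\[
\frac{1-x^3}{(1-x)^9}\quad(k=3),\qquad\frac{1+4x+10x^2+4x^3+x^4}{(1-x)^{12}}\quad(k=4),
\]
the latter by the resolution in \cite{GN}. This gives the constants in Theorem \ref{thm:main}.

\subsection{The Polar Terms}

In type (II) put $P_{d,q}=\fp_{d,q}=0$. In type (I) define
\[
\frac1{\varphi(q)}\sum_n\frac{A(d,n)c_q(n)}{n^s}=\zeta(s)^kF_{d,q}(s),\qquad P_{d,q}(x)=\Res_{s=1}\zeta(s)^kF_{d,q}(s)x^{s-1}.
\]
Then $P_{d,q}$ is real, and $F_{d,q}$ is a product over $p\mid dq$. If $p^a\,\|\,d$ and $p^j\,\|\,q$, the factor at $p$ is
\begin{equation}\label{eq:Fp}
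F_p(a,j;s)=\frac{(1-p^{-s})^k}{\varphi(p^j)}\sum_{b\geqslant0}\frac{A(p^a,p^b)c_{p^j}(p^b)}{p^{bs}}.
\end{equation}
Only $b\geqslant j-1$ contribute. For $|\alpha|\leqslant1/100$ it follows that
\begin{equation}\label{eq:Fbound}
F_p(a,j;1+\alpha)\ll\frac{((a+1)(j+1))^C}{p^{j(1-|\alpha|)}},\quad F_p(0,1;1+\alpha)=\frac{kp^{-\alpha}-1}p+O(p^{2|\alpha|-2}).
\end{equation}
Note that $|kp^{-\alpha}-1|\leqslant(k-1)p^{2|\alpha|}$. Computing the residue on the circle $|s-1|=1/\CL$, we find for $q,x,1/x\leqslant T^4$ that
\[
x^jP_{d,q}^{(j)}(x)\ll_j\fp_{d,q}:=\CL^{k-1}\fb(d)\varrho(q)/q.
\]
Here $\varrho$ is multiplicative, with $\varrho(p)=k-1+C/p$ and $\varrho(p^j)=(j+1)^C$ for $j\geqslant2$. Since $2(k-1)+(k-1)^2=\kappa-1$,
\begin{equation}\label{eq:p2}
\sum_{q\leqslant T^4}\varphi(q)\fp_{d,q}^2\ll\fb(d)^2\CL^{\kappa-1}.
\end{equation}

\subsection{Farey Arcs}

Put $\Omega(x)=(1+x^2)^{-5}$. For a finite sequence $\ba=(a_n)$ write $\widehat\ba(x)=\sum a_ne(nx)$, and define
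\[
\CN_v(\ba;R,N)=\sum_{\substack{q\leqslant R\\ v\mid q}}\ \sumx_{r\,(\mathrm{mod}\,q)}\int_{\mathbf R}\Big|\widehat\ba\Big(\frac rq+\beta\Big)\Big|^2\Omega\Big(\frac{qN\beta}R\Big)\nd\beta,\qquad\CN=\CN_1.
\]
A symmetric convex plane region of area $S$ contains $O(1+S)$ primitive lattice points. Applying this to the regions $|q|\leqslant R$, $|qx-r|\leqslant2^jR/N$, we get, uniformly in $x$,
\begin{equation}\label{eq:overlap}
\sum_{q\leqslant R}\ \sum_{r\in\mathbf Z,\,(r,q)=1}\Omega\Big(\frac{N(qx-r)}R\Big)^{4/5}\ll1+\frac{R^2}N.
\end{equation}
In particular,
\begin{equation}\label{eq:trivial}
\CN(\ba;R,N)\ll(1+R^2/N)\|\ba\|_2^2.
\end{equation}

\begin{lem}\label{lem:phase}
For a finite complex measure $\mu$ on $[1/2,2]$ and $Y\geqslant1$,
\[
\int_{\mathbf R}\Big|\int e(tx)\nd\mu(x)\Big|^2\Omega(t/Y)\nd t\asymp\int_{\mathbf R}\Big|\int x^{-it}\nd\mu(x)\Big|^2\Omega(t/Y)\nd t.
\]
\end{lem}

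\begin{proof}
By Plancherel and duality, the left side is comparable to
\[
\sup_\phi\ \Big|\int\phi\,\nd\mu\Big|^2\Big/\sum_{j\leqslant5}Y^{-2j}\|\phi^{(j)}\|_{L^2}^2.
\]
The right side has the same description in the variable $\log x$. As $Y\geqslant1$, a fixed smooth cutoff lets us restrict to $\phi$ supported in $[1/4,4]$. For such $\phi$ the change of variable alters the denominator by a bounded factor.
\end{proof}

We pass from primitive to additive characters by Gauss sums, as in the proof of \cite[Theorem 7.13]{IK}. Lemma \ref{lem:phase} and \eqref{eq:trivial} then give, for $\ba$ supported in $[N/2,2N]$, a hybrid large sieve with no logarithmic loss:
\begin{equation}\label{eq:hybrid}
\sum_{q\leqslant R}\frac q{\varphi(q)}\sumx_{\chi\,(\mathrm{mod}\,q)}\int_{\mathbf R}\Big|\sum_na_n\chi(n)n^{-it}\Big|^2\Omega\Big(\frac{qt}R\Big)\nd t\ll(R^2+N)\|\ba\|_2^2.
\end{equation}

\subsection{The Mean Square on Major Arcs}

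Let $\ba_d$ be the sequence $A(d,n)n^{-1/2}W(n/N)$, and put
\[
M_{d,q}(\beta)=\int_0^\infty P_{d,q}(x)W(x/N)e(\beta x)\frac{\nd x}{\sqrt x}.
\]

\begin{lem}\label{lem:major}
For $R\geqslant1$ and $N>0$,
\begin{multline}\label{eq:major}
\sum_{q\leqslant R}\ \sumx_{r\,(\mathrm{mod}\,q)}\int_{\mathbf R}\Big|\widehat\ba_d\Big(\frac rq+\beta\Big)-M_{d,q}(\beta)\Big|^2\Omega\Big(\frac{qN\beta}R\Big)\nd\beta\\
\ll\fb(d)^2\frac{R^2}N(\log2R)^{\kappa-1}.
\end{multline}
Moreover, for every $l\geqslant1$,
\begin{equation}\label{eq:multiples}
\sum_{l\mid n}\ba_d(n)=\frac1l\sum_{q\mid l}\varphi(q)M_{d,q}(0)+O\Big(\frac{\fb(d)\fb(l)}{\sqrt l}\Big).
\end{equation}
\end{lem}

\begin{proof}
For primitive $\chi$ and smooth $\phi$ supported in $[1/2,2]$, put
\begin{align*}
E(\chi,N;\phi)&=\sum_n\frac{\lambda_\Pi(n)\chi(n)}{\sqrt n}\phi\Big(\frac nN\Big)-\Res_{u=1/2}L(\tfrac12+u,\Pi\times\chi)\widetilde\phi(u)N^u\\
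&=\frac1{2\pi i}\int_{(0)}L(\tfrac12+u,\Pi\times\chi)\widetilde\phi(u)N^u\nd u.
\end{align*}
Then $E(1,N;W)\ll1$ for all $N$. Together with \eqref{eq:conv} and $\mathbf 1_{l\mid n}=l^{-1}\sum_{q\mid l}c_q(n)$, this gives \eqref{eq:multiples}.

\emph{Step 1: primitive characters.} We show that, uniformly in $N$,
\begin{equation}\label{eq:prim}
\sum_{q\leqslant R}\frac q{\varphi(q)}\sumx_{\chi\,(\mathrm{mod}\,q)}\int_{\mathbf R}\big|E(\chi,N;e(tx)W)\big|^2\Omega\Big(\frac{qt}R\Big)\nd t\ll R^2(\log2R)^{\kappa-1}.
\end{equation}
By Lemma \ref{lem:phase} we may replace $e(tx)$ by $x^{-it}$. Consider the range $Q\leqslant q(1+|t|)<2Q$, for dyadic $Q\geqslant1$. There $\Omega(qt/R)\ll\min\{1,(R/Q)^{10}\}$. So it suffices to bound the contribution of this range, without the weight $\Omega$, by $O(Q^2(\log2Q)^{\kappa-1})$.

If $N\leqslant Q^2$, this follows from \eqref{eq:hybrid} and \eqref{eq:l2}. Indeed the residue occurs only for $q=1$, when $1+|t|\asymp Q$, and it is then $O(1)$ by partial integration.

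If $N>Q^2$, then $M_0=Q^k/N\leqslant Q^2$, because $k\leqslant4$. Write
\[
E(\chi,N;x^{-it}W)=\frac{N^{it}}{2\pi i}\int_{(-1)}L(\tfrac12+it+u,\Pi\times\chi)\widetilde W(u)N^u\nd u,
\]
and apply the functional equation. After decreasing $\sigma_0$ if necessary, its factor is holomorphic and $O(Q^{-k\,\mathrm{Re}(u)}(1+|u|)^k)$ for $-1\leqslant\mathrm{Re}(u)\leqslant\sigma_0$. Cut the dual series into dyadic pieces of length $M$, and move the contour to $\mathrm{Re}(u)=\sigma_0$ for $M\leqslant M_0$. By Minkowski's inequality and \eqref{eq:hybrid}, the square root of the contribution is
\[
\ll\sum_M\min\Big\{\Big(\frac M{M_0}\Big)^{\sigma_0},\frac{M_0}M\Big\}(Q^2+M)^{1/2}(\log2M)^{\frac{\kappa-1}2}\ll Q(\log2Q)^{\frac{\kappa-1}2}.
\]
This proves \eqref{eq:prim}.

\emph{Step 2: all characters.} Apply Parseval's identity on $(\mathbf Z/q\mathbf Z)^\times$ to the $r$-sum in \eqref{eq:major}. Let $q=q^*h$ and let $\chi$ be primitive modulo $q^*$. M\"obius inversion gives
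\[
\sumx_{r\,(\mathrm{mod}\,q)}\bar\chi(r)e\Big(\frac{rn}q\Big)=\mathfrak g(\bar\chi)\sum_{l\mid(h,n)}l\,\mu(h/l)\bar\chi(h/l)\chi(n/l),
\]
where the Gauss sum $\mathfrak g(\bar\chi)$ has modulus $\sqrt{q^*}$. The term $M_{d,q}$ affects only the principal character, and by definition it removes exactly the polar term there. By \eqref{eq:conv}, the $r$-sum is therefore at most
\[
\frac q{\varphi(q)}\sum_{q^*h=q}\ \sumx_{\chi\,(\mathrm{mod}\,q^*)}\bigg(\sum_{l\mid h}\sum_j\frac{|B_{d,l}(j)|}{\sqrt j}\Big|E\Big(\chi,\frac N{lj};e(N\beta x)W\Big)\Big|\bigg)^2.
\]
Put $t=N\beta$. For each $h$, use Minkowski's inequality in $l,j$ and then \eqref{eq:prim} with $R/h$ in place of $R$. The left side of \eqref{eq:major} is thus
\[
\ll\frac{\fb(d)^2}N(\log2R)^{\kappa-1}\sum_{h\leqslant R}\frac h{\varphi(h)}\tau(h)^2\fb(h)^2\frac{R^2}{h^2}.
\]
The last sum is $O(R^2)$ by \eqref{eq:b}.
\end{proof}

\section{More on the Kuznetsov Formula}

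\subsection{The Twisted Formula}

For a finite sequence $\ba$ put
\[
\CS(\ba;f)=\sum_na_n\lambda_f(n)n^{-it_f},\qquad\CS(\ba;t)=\sum_na_n\sum_{l\mid n}l^{-2it}.
\]

\begin{lem}\label{lem:Kuz}
There is a constant $B_0=B_0(w)$ with the following property. Let $T^{-10}\leqslant\rho\leqslant T^{10}$. Let $\ba=(a_m)$ and $\bb=(b_n)$ be supported where $m,n\leqslant T^{10}$ and $m\rho,\,n/\rho\leqslant Y$. Then, up to a negligible multiple of $\|\ba\|_2\|\bb\|_2$,
\begin{multline}\label{eq:Kuz}
\big\langle\rho^{-2it_f}\CS(\ba;f),\CS(\bb;f)\big\rangle+\frac{2(1-\delta)}{\pi\mathcal W}\int\frac{w(t/T)\rho^{-2it}}{|\zeta(1+2it)|^2}\CS(\ba;t)\overline{\CS(\bb;t)}\nd t\\
=\frac1{\pi^2\mathcal W}\int w(t/T)\rho^{-2it}t\,\nd t\sum_na_n\bar b_n+\mathcal O,
\end{multline}
where
\[
\mathcal O\ll\sum_{\epsilon,\epsilon'=\pm1}\sum_{c\leqslant B_0Y/T}\frac1c\sumx_{x\,(\mathrm{mod}\,c)}\int_{-1}^1\Big|\widehat\ba\Big(\frac{x+\epsilon\rho e^u}c\Big)\widehat\bb\Big(\epsilon'\frac{\bar x+\epsilon\rho^{-1}e^{-u}}c\Big)\Big|\Omega(Tu)\nd u.
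\]
\end{lem}

\begin{proof}
Let $h$ be even, holomorphic in $|\mathrm{Im}(t)|\leqslant1$, and rapidly decaying there. The Kuznetsov formula for one parity (\cite[\S3]{CI}, normalized as in \cite[\S3.3]{Qi2}) is
\begin{multline*}
\sumd_f\omega_fh(t_f)\lambda_f(m)\lambda_f(n)+\frac{1-\delta}\pi\int_{\mathbf R}\frac{h(t)\tau_{it}(m)\tau_{it}(n)}{|\zeta(1+2it)|^2}\nd t\\
=\frac{\mathbf 1_{m=n}}{2\pi^2}\int_{\mathbf R}h(t)\tanh(\pi t)t\,\nd t+\sum_\pm\frac{(\pm1)^\delta}2\sum_c\frac{S(m,\pm n;c)}cH^\pm\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{multline*}
Here $\tau_{it}(n)=\sum_{ab=n}(a/b)^{it}$ and $H^\pm(z)=2\pi^{-2}\int h(t)B_t^\pm(z)\tanh(\pi t)t\,\nd t$. The Bessel kernels have the Mehler--Sonine representations
\[
B_t^+(z)=\int_{\mathbf R}\cos(z\cosh u)e^{2itu}\nd u,\qquad B_t^-(z)=\int_{\mathbf R}\cos(z\sinh u)e^{2itu}\nd u.
\]

Let $w_T$ be the convolution of $w(\cdot/T)$ with a fixed function whose Fourier transform lies in $C_c^\infty$ and equals $1$ near $0$. It is entire, and $w_T(t)-w(t/T)\ll_A(T+|t|)^{-A}$ on $\mathbf R$. Take
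\[
h(t)=w_T(t)v^{-2it}+w_T(-t)v^{2it},\qquad v=\rho\sqrt{m/n}.
\]
The usual contour shift to $\mathrm{Re}(it)=3/8$ gives $H^\pm(z)\ll T^Cz^{3/4}$ for $z\leqslant1$. By Weil's bound, the terms with $c$ beyond a large power of $T$ are negligible. Elsewhere we may replace $w_T(t)$ by $w(t/T)$ and $\tanh(\pi t)$ by $\mathrm{sgn}(t)$, since $B_t^\pm(z)\ll\log(2+|t|)+|\log z|$. Then $H^\pm(4\pi\sqrt{mn}/c)$ becomes
\[
T^2\int_{\mathbf R}g(Tu)\cos\Big(2\pi\frac{m\rho e^u\pm n\rho^{-1}e^{-u}}c\Big)\nd u,\qquad g(u)=\frac4{\pi^2}\int w(t)te^{2itu}\nd t.
\]
As $g$ is Schwartz, we may cut this smoothly to $|u|\leqslant1$. If $c>B_0Y/T$, the argument of the cosine has derivatives $O(T/B_0)$, whereas $g(Tu)$ has frequencies $\asymp T$. For large $B_0$, repeated partial integration makes these terms negligible. For the remaining $c$, open the Kloosterman sum and the cosine, and sum over $m$ and $n$.
\end{proof}

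\subsection{Reduction to Farey Arcs}

\begin{lem}\label{lem:arcs}
In Lemma \ref{lem:Kuz}, let $\rho=d_1/d_2$, and suppose that $d_1^2m,\,d_2^2n\leqslant2X$ on the supports. Put $g=(d_1,d_2)$, $v_i=d_i/g$, and $N_i=X/d_i^2$. Then
\[
\mathcal O\ll\sum_{\nu\geqslant1}\CN_{v_2}(\ba;R_1,N_1)^{1/2}\CN_{v_1}(\bb;R_2,N_2)^{1/2},\qquad R_i=\frac{2B_0X}{d_ig\nu T}.
\]
Note that $R_i^2/N_i\asymp X/(g\nu T)^2$.
\end{lem}

\begin{proof}
Take $Y=2X/d_1d_2$, and fix $\epsilon,\epsilon'$. Sort the pairs $(c,x)$ according to
\[
\nu=(xv_2+\epsilon v_1,c)=(\bar xv_1+\epsilon v_2,c).
\]
Since $(v_1,v_2)=1$, the fraction $(x+\epsilon\rho)/c$ has reduced denominator $q_1=cv_2/\nu\leqslant R_1$. For fixed $\nu$, this fraction modulo one determines $c$ and $x$. Likewise $(\bar x+\epsilon/\rho)/c$ has reduced denominator $q_2=cv_1/\nu\leqslant R_2$.

Apply Cauchy's inequality to the sum and integral, with weight $\rho/c$ on the first factor and $1/\rho c$ on the second. In the first, substitute $\beta=\epsilon\rho(e^u-1)/c$. Then $\rho\,\nd u/c\asymp|\nd\beta|$ and $T|u|\asymp q_1N_1|\beta|/R_1$. The second factor is symmetric.
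\end{proof}

\subsection{A Large Sieve in Two Variables}

\begin{lem}\label{lem:sieve}
Let $K,Z>0$, and let $b(r,m)$ be supported on $r\leqslant K$, $m\leqslant Zr$. Then
\[
\Big\|\sum_{r,m}b(r,m)\lambda_f(m)(m/r^2)^{it_f}\Big\|\ll\Big(1+\frac{K+KZ}T\Big)^4\|b\|_2.
\]
\end{lem}

\begin{proof}
If $K+KZ>T^2$, this is trivial from $\lambda_f(m)\ll m$. Otherwise conjugate the sum, expand the square, and apply Lemma \ref{lem:Kuz} with $\rho=r_2/r_1$. The total Eisenstein contribution is non-negative, so we drop it.

For the part $r\leqslant T/(2B_0(1+Z))$ the $c$-sum is empty. The diagonal is $O(\|b\|_2^2)$ by the mean value theorem for Dirichlet polynomials.

Split the rest into $O(\log(2+(K+KZ)/T))$ ranges $K_1<r\leqslant2K_1$, and treat each separately. The diagonal is $O((1+K/T)\|b\|_2^2)$. In $\mathcal O$ we have $c\ll KZ/T$, and we bound the product by the sum of the two squares. Fix $c$ and $r_1$, and let $\ba=\bar b(r_1,\cdot)$. With $\xi=e^ur_2/r_1$, the first square contributes
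\[
\ll\frac1c\sum_{x\,(\mathrm{mod}\,c)}\int_{1/6}^6\Big|\widehat\ba\Big(\frac{x+\epsilon\xi}c\Big)\Big|^2\sum_{r_2}\Omega\Big(T\log\frac{\xi r_1}{r_2}\Big)\nd\xi\ll\Big(1+\frac KT\Big)\|\ba\|_2^2.
\]
The second square is symmetric. Summing over $c$, $r_1$, and the ranges finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:mean}: the Mean Value Formula}

\subsection{Regularization}

Let $1/2\leqslant X\leqslant T^3$ and $0<\Lambda\leqslant T/\sqrt X$. Define
\[
A^\sharp(d,n)=\sum_qc_q(n)P_{d,q}(n)V\Big(\frac{qT}{\Lambda dn}\Big),\qquad A^\flat=A-A^\sharp.
\]
In type (II), $A^\sharp=0$. Split $\CA[U]=\CA^\sharp[U]+\CA^\flat[U]$ and $\ba_d=\ba_d^\sharp+\ba_d^\flat$ accordingly. With $N=X/d^2$ in the definition of $\ba_d$, we have
\[
\CA^\flat[W(\cdot/X)]=\sum_dd^{-1-2it_f}\CS(\ba_d^\flat;f).
\]
Put $K=\Lambda dN/2T$, so that $K\leqslant\sqrt N$. On the support of $\ba_d$, the cutoff $V(qT/\Lambda dn)$ equals $1$ for $q\leqslant K$ and vanishes for $q\geqslant8K$.

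\begin{lem}\label{lem:flat}
We have $\|\ba_d^\flat\|_2^2\ll\fb(d)^2\CL^{\kappa-1}$. If $R\leqslant K$, then
\[
\CN(\ba_d^\flat;R,N)\ll\fb(d)^2\CL^{\kappa-1}R^2/N.
\]
\end{lem}

\begin{proof}
Poisson summation gives $\widehat{\ba_d^\sharp}(x)=\sum_{r/q}M^*_q(x-r/q)$, summed over all reduced fractions with $q\leqslant8K$. Here $M_q^*$ is $M_{d,q}$ with the cutoff $V$ inserted in the integral. Thus $M_q^*=M_{d,q}$ for $q\leqslant K$, and $M_q^*(\beta)\ll\fp_{d,q}\sqrt N(1+N|\beta|)^{-3}$. Put
\[
\Theta(x)=\sum_{r/q,\ q\leqslant8K}\frac{\fp_{d,q}\sqrt N}{(1+N|x-r/q|)^2}.
\]
These fractions are $\gg1/N$ apart. So Cauchy's inequality and \eqref{eq:p2} give $\int_0^1\Theta^2\ll\fb(d)^2\CL^{\kappa-1}$. With \eqref{eq:l2}, this proves the first bound.

Now let $q\leqslant R\leqslant K$ and $x=r/q+\beta$. Then
\[
\widehat{\ba_d^\flat}(x)=\big(\widehat\ba_d(x)-M_{d,q}(\beta)\big)-\Xi,\qquad\Xi=\sum_{r'/q'\neq r/q}M_{q'}^*(x-r'/q').
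\]
Lemma \ref{lem:major} handles the bracket. If $|\beta|\leqslant1/16qK$, every term of $\Xi$ has $N|x-r'/q'|\gg\sqrt N/R$, so $\Xi\ll\Theta(x)R/\sqrt N$. If $|\beta|>1/16qK$, then $\Omega(qN\beta/R)^{1/5}\ll R^2/N$. In both cases
\[
|\Xi|^2\Omega(qN\beta/R)\ll(R^2/N)\,\Theta(x)^2\Omega(qN\beta/R)^{4/5},
\]
and \eqref{eq:overlap} finishes the proof.
\end{proof}

\subsection{Application of the Vorono\"i Formula}

We say that $U$ has \emph{length} $X$ if it is supported in $(0,2X]$ and $x^jU^{(j)}(x)\ll1$ for $j\leqslant J$. The next lemma shows that the whole model, summed over all scales, is hardly larger than a single dyadic block.

\begin{lem}\label{lem:sharp}
If $U$ has length $X$, then
\[
\|\CA^\sharp[U]\|\ll(1+X/T^2)^2\CL^{(\kappa-1)/2}\log^2(2+\Lambda).
\]
\end{lem}

\begin{proof}
By the Hecke relations, $D_q(s)=\sum_nc_q(n)\lambda_f(n)n^{-s}$ equals
\[
L(s,f)\,q^{1-s}\prod_{p^j\|q}\big(\lambda_f(p^j)-(p^{-s}+p^{s-1})\lambda_f(p^{j-1})+p^{-1}\lambda_f(p^{j-2})\big),
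\]
where $\lambda_f(p^{-1})=0$. Write $L(s,f)=\gamma(s,f)L(1-s,f)$. Then $D_q$ is entire, and $D_q(s)=q^{1-2s}\gamma(s,f)D_q(1-s)$.

Put $\Phi_{d,q}(x)=P_{d,q}(x)V(qT/\Lambda dx)U(d^2x)$. This is supported on $x\geqslant x_0=qT/2\Lambda d$, and it vanishes unless $dq\leqslant K_0=4\Lambda X/T$, in which case $x_0\geqslant1/8$. Mellin inversion and the functional equation give
\[
\CA^\sharp[U]=\sum_{d,q,m}\frac{c_q(m)\lambda_f(m)}{d\sqrt m}\Big(\frac m{d^2q^2}\Big)^{it_f}\frac1{2\pi i}\int_{(-\sigma)}\gamma(s_f+u,f)\Big(\frac m{q^2}\Big)^u\widetilde\Phi_{d,q}(u)\nd u.
\]
In each term we may choose any $0<\sigma\leqslant5$. On that line
\[
\gamma(s_f+u,f)\ll T^\sigma(1+|u|)^{10},\qquad\widetilde\Phi_{d,q}(u)\ll\sigma^{-1}x_0^{-\sigma}\fp_{d,q}(1+|u|)^{-12}.
\]
The powers of $\sigma$ combine to give $(Tq^2/mx_0)^\sigma=(2\Lambda dq/m)^\sigma$.

For $j\in\mathbf Z$ put $Z=2^j\Lambda$, and collect the terms with $Zdq/2<m\leqslant Zdq$. Take $\sigma=5$ if $j\geqslant0$, and $\sigma=1/|j|$ if $j<0$. Apply Minkowski's inequality in $u$, and bound $\gamma(s_f+u,f)$ pointwise. What remains is a sum as in Lemma \ref{lem:sieve}, with $r=dq$. Since $K_0\leqslant4\sqrt X$ and $K_0Z\leqslant2^{j+2}T$, these terms have norm
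\begin{equation}\label{eq:jth}
\ll(1+X/T^2)^2(1+|j|)\min\{1,2^{-j}\}\|b_j\|_2,\qquad b_j(r,m)=\sum_{dq=r}\frac{\fp_{d,q}\,(q,m)}{d\sqrt m},
\end{equation}
where $b_j$ is restricted to $r\leqslant K_0$ and $Zr/2<m\leqslant Zr$. In this range
\[
\sum_m\frac{(q,m)^2}m\ll\sum_{l\mid q,\ l\leqslant Zdq}l\leqslant q\min\{1,Zd\}^{1/4}\sum_{l\mid q}l^{-3/4}.
\]
By Minkowski's inequality in the factorizations $r=dq$,
\[
\|b_j\|_2^2\ll\min\{1,Z\}^{1/4}\CL^{2k-2}\sum_{r\leqslant K_0}\frac1r\Big(\sum_{dq=r}\frac{\fb(d)}{d^{3/8}}\varrho(q)\sum_{l\mid q}l^{-3/4}\Big)^2.
\]
The bracket is multiplicative in $r$, bounded by $\tau(r)^C$, and equal to $k-1+O(p^{-3/8})$ at primes. Hence $\|b_j\|_2^2\ll\min\{1,2^j\Lambda\}^{1/4}\CL^{\kappa-1}$. Summing \eqref{eq:jth} over $j$ proves the lemma.
\end{proof}

\subsection{The Bound for a Dyadic Block}

We prove Theorem \ref{thm:mean}(i). The sum is empty for $X<1/2$ and the bound is trivial for $X>T^3$. Otherwise take $\Lambda=\min\{1,T/\sqrt X\}$. By Lemma \ref{lem:sharp}, it remains to treat $\CA^\flat[W(\cdot/X)]$.

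Let $R=2B_0X/dg\nu T$, as in Lemma \ref{lem:arcs}. If $g\nu\geqslant4B_0/\Lambda$, then $R\leqslant K$ and Lemma \ref{lem:flat} applies. If not, then $(g\nu)^2\ll1+X/T^2$ and we use \eqref{eq:trivial}. In both cases
\begin{equation}\label{eq:Nall}
\CN(\ba_d^\flat;R,N)\ll(1+X/T^2)^2\fb(d)^2\CL^{\kappa-1}(g\nu)^{-2}.
\end{equation}

Let $\CA_D^\flat$ be the part with $D\leqslant d<2D$. Expand its square by Lemma \ref{lem:Kuz}, and drop the non-negative Eisenstein contribution. By the mean value theorem, the diagonal is
\[
\ll(1+D/T)\sum_d\|\ba_d^\flat\|_2^2/d^2,\qquad\text{where }D\leqslant\sqrt{2X}.
\]
Let $\tau^*(D)$ be the largest number of divisors below $2D$ that an integer $q\leqslant T^4$ can have. By Lemma \ref{lem:arcs} and symmetry, the off-diagonal is
\[
\ll\frac1{D^2}\sum_{d}\sum_{g\mid d}\sum_\nu\sum_{v<2D}\CN_v(\ba_d^\flat;R,N)\leqslant\frac{\tau^*(D)}{D^2}\sum_d\sum_{g\mid d}\sum_\nu\CN(\ba_d^\flat;R,N).
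\]
The point is that $R$ does not depend on $v$. By \eqref{eq:Nall} and \eqref{eq:b},
\[
\|\CA_D^\flat\|^2\ll(1+X/T^2)^2\CL^{\kappa-1}(\log2D)^C\,\tau^*(D)/D.
\]
Trivially $\tau^*(D)\leqslant2D$. As $q$ has $O(\CL)$ prime factors, Rankin's trick gives also
\[
\tau^*(D)\leqslant(2D)^{1-\ve}\max_q\prod_{p\mid q}(1-p^{\ve-1})^{-1}\leqslant(2D)^{1-\ve}\exp(O(\CL^\ve)).
\]
Thus the sum of $\|\CA_D^\flat\|$ over dyadic $D$ is $O((1+X/T^2)\CL^{(\kappa-1)/2+C\ve})$. This proves (i).

\subsection{The Off-diagonal and Eisenstein Terms}

We turn to (ii). From now on
\[
\Lambda=\exp(\CL^{1/8}).
\]

\begin{lem}\label{lem:diag}
If $U$ and $U'$ have length $T^2/\Lambda^4$, then
\[
\langle\CA^\flat[U],\CA^\flat[U']\rangle=\sum_{d,n}\frac{|A^\flat(d,n)|^2}{d^2n}U(d^2n)\overline{U'(d^2n)}+O(\CL^C/\Lambda).
\]
\end{lem}

\begin{proof}
Cut $U$ and $U'$ into $O(\CL)$ blocks $W(\cdot/X)$ with $X\ll T^2/\Lambda^4$. Apply Lemma \ref{lem:Kuz} to each pair of blocks and each pair $d_1,d_2$.

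\emph{The off-diagonal.} Consider blocks of sizes $X_1\leqslant X_2$, the other case being symmetric. Use Lemma \ref{lem:arcs} with $X=X_2$. For the shorter block, \eqref{eq:trivial} gives $\CN\ll\fb(d_1)^2\CL^{\kappa-1}$. For the longer one we have $R_2\leqslant K$, because $\Lambda\geqslant4B_0$. So Lemma \ref{lem:flat} gives $\CN\ll\fb(d_2)^2\CL^{\kappa-1}/\Lambda^4\nu^2$. Only $\nu\leqslant T$ occur. Summing with the weights $1/d_1d_2$ and using \eqref{eq:b}, we get $O(\CL^C/\Lambda^2)$.

\emph{The diagonal.} The terms $d_1=d_2$ give the main term. We have $d_i\ll T/\Lambda^2$, so for $d_1\neq d_2$ partial integration bounds the normalized $t$-integral in \eqref{eq:Kuz} by $O(\Lambda^{-4}|d_1-d_2|^{-2})$. These terms contribute $O(\CL^C/\Lambda^4)$.

\emph{The Eisenstein term.} Recall that $1/\zeta(1+2it)\ll\CL$. By Minkowski's inequality, \eqref{eq:b}, and the Montgomery--Vaughan mean value theorem, it suffices to show for each block that
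\begin{equation}\label{eq:Eis}
\sum_{l\leqslant2N}(T+l)\Big|\sum_{l\mid n}\ba_d^\flat(n)\Big|^2\ll\tau(d)^C\fb(d)^2\CL^C\,T^2/\Lambda.
\end{equation}
In type (II) this is immediate from \eqref{eq:multiples} and \eqref{eq:b}.

In type (I), $|c_q(n)|\leqslant(q,n)$ gives $A^\flat(d,n)\ll\tau(dn)^C\CL^C$. By Cauchy's inequality, the terms $l>K$ contribute
\[
\ll(TN/K+N)\sum_n\tau(n)|\ba_d^\flat(n)|^2.
\]
This is admissible, since $TN/K=2T^2/\Lambda d$. For $l\leqslant K$ we use $c_q(n)=\sum_{j\mid(q,n)}j\mu(q/j)$ and compare sums with integrals. For $\phi\in C_c^1(0,\infty)$ this gives
\begin{equation}\label{eq:ram}
\sum_{l\mid n}c_q(n)\phi(n)=\mathbf 1_{q\mid l}\frac{\varphi(q)}l\int\phi+O\big(q\tau(q)\|\phi'\|_{L^1}\big).
\end{equation}
Hence $\sum_{l\mid n}\ba_d^\sharp(n)$ equals the main term of \eqref{eq:multiples}, up to $O(\fb(d)\CL^CK/\sqrt N)$. So the inner sum in \eqref{eq:Eis} is $O(\fb(d)\CL^C)$. As $K\ll T/\Lambda^3$, these terms are admissible too.
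\end{proof}

\subsection{Evaluation of the Diagonal}

\begin{lem}\label{lem:mass}
Fix $d$ and $0<\theta\leqslant2$. If $X=T^{\theta+o(1)}\leqslant T^2/\Lambda^4$, then
\[
\sum_n\frac{|A^\flat(d,n)|^2}nV\Big(\frac{d^2n}X\Big)=\big(a_\Pi(d)G(\theta)+o(1)\big)\frac{\CL^\kappa}{\kappa!}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:ad} and Karamata's theorem, the same sum with $A$ in place of $A^\flat$ is $(a_\Pi(d)\theta^\kappa+o(1))\CL^\kappa/\kappa!$. This settles type (II).

In type (I), expand $(A-A^\sharp)^2$ and work in smooth dyadic blocks $n\asymp N$. Here $K\ll\sqrt N/\Lambda$, and $A^\sharp=0$ unless $K\geqslant1/8$. M\"obius inversion of \eqref{eq:multiples} and \eqref{eq:ram} gives
\begin{align*}
\sum_nA(d,n)c_q(n)\frac{W(n/N)}n&=\varphi(q)\int P_{d,q}(x)W(x/N)\frac{\nd x}x+O\big(\tau(q)^C\sqrt{q/N}\big),\\
\sum_nc_q(n)c_{q'}(n)\frac{W(n/N)}n&=\mathbf 1_{q=q'}\varphi(q)\int W(x/N)\frac{\nd x}x+O\big(qq'\tau(q)\tau(q')/N\big).
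\end{align*}
Absorb the factors $P_{d,q}V/\fp_{d,q}$ into $W$, and sum over $q,q'\leqslant8K$. The errors total $O(\CL^C/\Lambda)$. So the replacement of $A$ by $A^\flat$ decreases the sum by
\begin{equation}\label{eq:removed}
\int\sum_q\varphi(q)P_{d,q}(x)^2\,(2V-V^2)\Big(\frac{qT}{\Lambda dx}\Big)V\Big(\frac{d^2x}X\Big)\frac{\nd x}x+o(1).
\end{equation}
The $q$-sum lies between $\Sigma(x,Y)$ and $\Sigma(x,2Y)$, where
\[
\Sigma(x,Y)=\sum_{q\leqslant Y}\varphi(q)P_{d,q}(x)^2,\qquad Y=\Lambda dx/T.
\]

By \eqref{eq:Fbound},
\[
\sum_q\frac{\varphi(q)F_{d,q}(1+\alpha)F_{d,q}(1+\beta)}{q^z}=\frac{\zeta(1+z+\alpha+\beta)^{k^2}\zeta(1+z)}{\zeta(1+z+\alpha)^k\zeta(1+z+\beta)^k}H_d(z,\alpha,\beta),
\]
where $H_d$ is holomorphic and bounded for $\mathrm{Re}(z)\geqslant-1/4$ and small $\alpha,\beta$. We claim that $H_d(0,0,0)=a_\Pi(d)$. The functions $c_{p^j}/\sqrt{\varphi(p^j)}$ form an orthonormal basis of the radial functions in $L^2(\mathbf Z_p)$. Apply Parseval's identity to $x\mapsto(1-1/p)^{k-1}A(p^a,p^{v_p(x)})$. By \eqref{eq:Fp} it reads
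\[
\sum_{j\geqslant0}\varphi(p^j)F_p(a,j;1)^2=\Big(1-\frac1p\Big)^{2k-1}\sum_{b\geqslant0}\frac{A(p^a,p^b)^2}{p^b}.
\]
On multiplying by $(1-1/p)^{(k-1)^2}$, we see that the Euler factors of $H_d(0,0,0)$ and $a_\Pi(d)$ agree.

Write both residues in $P_{d,q}(x)^2$ as integrals over $|\alpha|=|\beta|=1/\CL$. Perron's formula and the classical zero-free region evaluate the sum over $q\leqslant T^v$ as an integral over $|z|=3/\CL$, with error $O(1)$, uniformly for $\ve\leqslant v\leqslant2$. After rescaling the three variables by $\CL$, we get, uniformly for such $v$ and $0\leqslant u\leqslant2$,
\[
\Sigma(T^u,T^v)=\big(a_\Pi(d)\mathcal R(u,v)+o(1)\big)\CL^{\kappa-1},
\]
where
\[
\mathcal R(u,v)=\frac1{(2\pi i)^3}\oint_{|\alpha|=1}\oint_{|\beta|=1}\oint_{|z|=3}\frac{e^{u(\alpha+\beta)+vz}(z+\alpha)^k(z+\beta)^k}{\alpha^k\beta^kz^2(z+\alpha+\beta)^{k^2}}\nd z\,\nd\beta\,\nd\alpha.
\]
The integrand in \eqref{eq:removed} vanishes for $x<T/2\Lambda d$. So by \eqref{eq:p2} the range $x\leqslant T^{1+\ve}$ contributes at most a fixed multiple of $\ve\CL^\kappa$. Hence \eqref{eq:removed} equals
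\begin{equation}\label{eq:Rint}
\Big(a_\Pi(d)\int_1^{\max\{1,\theta\}}\mathcal R(u,u-1)\nd u+o(1)\Big)\CL^\kappa.
\end{equation}

To compute this, substitute $\xi=z+\alpha+\beta$ and expand in $a=\alpha/\xi$ and $b=\beta/\xi$. Since $1-a-b=(1-a)(1-b)-ab$,
\[
\sum_{i,j}C_{ij}a^ib^j:=\frac{(1-a)^k(1-b)^k}{(1-a-b)^2}=\sum_{l\geqslant0}(l+1)(ab)^l\big((1-a)(1-b)\big)^{k-2-l}.
\]
With $m=(k-1)^2+1+i+j$, we find for $\theta\geqslant1$ that
\[
\kappa!\int_1^\theta\mathcal R(u,u-1)\nd u=\sum_{i,j=0}^{k-1}C_{ij}\frac{\kappa!\,(\theta-1)^m}{(k-1-i)!\,(k-1-j)!\,m!}.
\]
For $k=3$ and $k=4$ the matrices $(C_{ij})$ are
\[
\begin{pmatrix}1&-1&0\\-1&3&0\\0&0&3\end{pmatrix},\qquad
\begin{pmatrix}1&-2&1&0\\-2&6&-4&0\\1&-4&6&0\\0&0&0&4\end{pmatrix}.
\]
Inserting them gives $\theta^\kappa-G(\theta)$, with $G$ as in Definition \ref{defn:G}. The lemma now follows from \eqref{eq:Rint}.
\end{proof}

\subsection{Conclusion}

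Let $j\geqslant0$ be minimal with $X=2^{-j}T^\theta\leqslant T^2/\Lambda^4$, and put $U(x)=x^{-iy}V(x/X)$. Define $X'$ and $U'$ in the same way from $\theta'$. After division by $(1+|y|)^J$, both weights have length $T^2/\Lambda^4$.

The difference $\CA_y(\theta)-\CA[U]$ consists of $O(\CL^{1/8})$ dyadic blocks. So part (i) and Lemma \ref{lem:sharp} give
\[
\|\CA_y(\theta)-\CA^\flat[U]\|\ll(1+|y|)^J\CL^{\kappa/2-1/4},
\]
and likewise for $\theta'$. By Lemmas \ref{lem:flat} and \ref{lem:diag}, the norms of $\CA^\flat[U]$ and $\CA^\flat[U']$ are $O((1+|y|)^J\CL^{\kappa/2})$. Therefore
\[
\langle\CA_y(\theta),\CA_y(\theta')\rangle=\sum_{d,n}\frac{|A^\flat(d,n)|^2}{d^2n}V\Big(\frac{d^2n}X\Big)V\Big(\frac{d^2n}{X'}\Big)+o\big((1+|y|)^{2J}\CL^\kappa\big).
\]
For large $T$ we have $X\leqslant X'$. By Lemma \ref{lem:flat}, we may delete the last factor $V$ at a cost of $O(\CL^{\kappa-1})$. The same lemma bounds the $d$-th term by $O(\fb(d)^2d^{-2}\CL^\kappa)$, which is summable by \eqref{eq:b}. By dominated convergence, Lemma \ref{lem:mass}, and \eqref{eq:ad}, the sum is $(a_\Pi G(\theta)+o(1))\CL^\kappa/\kappa!$. This proves Theorem \ref{thm:mean}(ii). \qed

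\end{document}
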